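\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\title[Klt pairs with nef anti-log canonical class]{Klt pairs with nef anti-log canonical class: orbifold tensors and the slope rationally connected quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\wq}{\widetilde{q}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\ho}{\widehat{\omega}}
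\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a compact K\"ahler klt pair, with arbitrary rational coefficients, such that $-(K_X+\Delta)$ is nef. We prove that a quasi-\'etale cover of $(X,\Delta)$ is the product of irreducible Calabi--Yau varieties, irreducible holomorphic symplectic varieties, irreducible Calabi--Yau pairs, and a locally constant family of slope rationally connected pairs over a torus. For smooth $X$, this proves the conjecture of Campana, Cao and Matsumura on the slope rationally connected quotient. We classify the identity component of the closure of the holonomy group of an irreducible pair. We deduce that the orbifold symmetric differentials of $(X,\Delta)$ form the ring of invariants of a finite linear group, so that they satisfy Kobayashi's bound. This bound fails for log canonical pairs. These results extend theorems of Dailly on projective varieties with semipositive anticanonical bundle.
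\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A compact K\"ahler manifold with semipositive Ricci curvature has few symmetric differentials. Kobayashi \cite{Kob80} showed that those of degree $m$ form a space of dimension at most $\binom{m+k-1}{m}$, where $k$ is the dimension of the euclidean factor of the universal cover. Greb, Guenancia and Kebekus \cite{GGK19} obtained the same bound for klt varieties with $K_X\equiv0$. There, $k$ is the augmented irregularity $\wq(X)$, the supremum of $h^0(X',\Omega^{[1]}_{X'})$ over the finite quasi-\'etale covers $X'\to X$. Dailly recently treated the singular semipositive case.

\begin{theo}\textup{\cite[Thms.~A, B, D]{Dai26}}\label{Dailly}
Let $X$ be a projective klt variety such that $-K_X$ has a smooth metric with semipositive curvature. Then
$$h^0(X,\Sym^{[m]}\Omega^{[1]}_X)\leq\binom{m+\wq(X)-1}{m}.$$
If $X$ has canonical singularities, then the Albanese map of some finite quasi-\'etale cover is locally constant, and its fiber is a product of irreducible Calabi--Yau (ICY), irreducible holomorphic symplectic (IHS) and hereditarily rationally connected varieties.
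\end{theo}

A variety is hereditarily rationally connected if all its finite quasi-\'etale covers are rationally connected. The proof of Theorem~\ref{Dailly} uses the holonomy of a metric with $\Ric\geq0$, and such a metric need not exist when $-K_X$ is only nef.

For a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef, the works \cite{CH19,CCM21,MW25,MWWZ} show that the maximal rationally connected fibration is locally constant on a quasi-\'etale cover. They do not decompose its fiber, which can still carry tensors. For instance, $\PP^1$ with a klt boundary of degree $2$ is rationally connected, but it behaves like a torus. The fibration that takes the boundary into account is Campana's slope rationally connected quotient \cite{Cam16}. Campana, Cao and Matsumura conjectured that it is a locally trivial fibration of pairs when $X$ is smooth, and they proved this for log smooth surfaces \cite[Conj.~1.5, Thm.~1.6]{CCM21}.\\

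In this article, we extend Theorem~\ref{Dailly} to all compact K\"ahler klt pairs with $-(K_X+\Delta)$ nef, and we prove this conjecture. Boundaries have arbitrary rational coefficients. Let $\cA(X,\Delta)=\bigoplus_m\cA_m(X,\Delta)$ be the algebra of orbifold symmetric differentials, that is, of those which are bounded for a cone metric along $\Delta$. Let $q^+(X,\Delta)$ be the augmented irregularity of the pair, the maximal number of independent adapted $1$-forms on a finite cover (Definition~\ref{def tensors}).

\begin{theoalph}\label{A}
Let $(X,\Delta)$ be a compact K\"ahler klt pair such that $-(K_X+\Delta)$ is nef.\\
$(i)$ The number $k:=q^+(X,\Delta)$ is at most $\dim X$, and there is a finite group $\Gamma\subset\GL(k,\C)$ such that $\cA(X,\Delta)\simeq\C[x_1,\dots,x_k]^\Gamma$ as graded algebras. In particular, for $m\geq1$,
$$\dim\cA_m(X,\Delta)\leq\binom{m+k-1}{m}.$$
$(ii)$ The same statements hold for $\bigoplus_mH^0(X,\Sym^{[m]}\Omega^{[1]}_X)$, with $k:=\wq(X)$.
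\end{theoalph}

Tori attain the bound. The assumption on the singularities is also optimal in $(i)$: Proposition~\ref{lc example} gives a log smooth pair with reduced boundary and $K_X+\Delta\sim0$ which violates it.

Theorem~\ref{A} follows from a structure theorem and a computation of holonomy groups. Two kinds of pieces appear in addition to the classical ones (Definition~\ref{def pieces}). For a \emph{slope rationally connected} pair, all non-zero subsheaves of the orbifold cotangent sheaf have negative degree. For an \emph{irreducible Calabi--Yau pair} $(Z,\Delta)$, we have $K_Z+\Delta\sim_\Q0$ and $\wq(Z)=0$, and the orbifold cotangent sheaf is stable on every quasi-\'etale cover.

\begin{theoalph}\label{B}
Let $(X,\Delta)$ be a compact K\"ahler klt pair such that $-(K_X+\Delta)$ is nef. Then it has a finite quasi-\'etale cover of the form
$$(X',\Delta')\simeq Y\times\prod_i(Z_i,\Delta_i)\times(P,\Delta_P),$$
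where:
\begin{itemize}
\item $Y$ is a product of ICY and IHS varieties,
\item each $(Z_i,\Delta_i)$ is an irreducible Calabi--Yau pair with $\Delta_i\neq0$,
\item $(P,\Delta_P)$ is a locally constant fibration over a torus $T$ of dimension $\wq(X)$, whose fiber $(S,\Delta_S)$ is slope rationally connected.
\end{itemize}
Moreover, $S$ is hereditarily rationally connected.
\end{theoalph}

For $\Delta=0$, this gives the second part of Theorem~\ref{Dailly} with ``nef'', ``klt'' and ``K\"ahler'' in place of ``semipositive'', ``canonical'' and ``projective''.\\

\noindent
\emph{Strategy of the proof}\\
We reduce to the case where $X$ is projective and $\wq(X)=0$. A Bochner formula shows that the subsheaves of the orbifold cotangent sheaf have non-positive degree. The main point is that every subsheaf of degree zero comes from a factor of a quasi-\'etale cover (Theorem~\ref{splitting}). Such a subsheaf defines a multivalued $p$-form with fractional poles along a part $B$ of $\Delta$. When the coefficients of $B$ have the form $1-\frac1r$, a cyclic cover removes these poles. For other coefficients, this cover creates a negative boundary, to which the structure theorems do not apply. We use instead the family of Fermat hypersurfaces
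$$s\,y_0^N+x_1^N+\dots+x_{N-1}^N=0,\qquad\dv s=NB.$$
Its total space, with the pull-back of $\Delta-B$, is klt and has nef anti-log canonical class. The product of the multivalued form with the volume form of the fibers is single-valued and holomorphic. Hence \cite{MW25} splits the total space, and we show that this splitting descends.\\

When $X$ is smooth, no cover is needed to obtain the fibration. For projective $X$, the next statement is \cite[Conj.~1.5]{CCM21}.

\begin{theoalph}\label{C}
Let $X$ be a compact K\"ahler manifold and $(X,\Delta)$ a klt pair such that $-(K_X+\Delta)$ is nef. There are a klt pair $(R,\Delta_R)$ with $R$ smooth and $K_R+\Delta_R\sim_\Q0$, a slope rationally connected pair $(S,\Delta_S)$, and a holomorphic map $f:X\to R$ such that
$$(f^{-1}(U),\Delta)\simeq(U,\Delta_R)\times(S,\Delta_S)$$
over every sufficiently small open set $U\subset R$.
\end{theoalph}

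It remains to describe the irreducible pairs. They carry Ricci-flat K\"ahler metrics with cone singularities along the boundary.

\begin{theoalph}\label{D}
Let $(Z,\Delta)$ be an irreducible Calabi--Yau pair of dimension $n$, and let $\omega$ be its singular Ricci-flat metric in an ample class. Let $G\subset\Un(n)$ be the closure of the holonomy group of $\omega$ on $Z_\reg\setminus\Supp\Delta$. Then either $G$ is finite, or $n\geq2$ and $G^\circ$ is $\SU(n)$ or $\Sp(n/2)$ in its standard representation.
\end{theoalph}

\noindent
\emph{Strategy of the proof}\\
The case $\Delta=0$ is in \cite{GGK19}. The new difficulty is that a flat cone metric may have infinite holonomy, on which Berger's classification gives no information. We use the fact that the holonomy of a flat metric around a component of $\Delta$ is a complex reflection. If the complexified Lie algebra of $G$ contains an element of rank one, a theorem of Cartan applies. Otherwise, the reflections of order at least $3$ generate a finite normal subgroup, and a finite cover removes those of order $2$.\\

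Let us indicate what we borrow. The approximation argument of Section~\ref{sec Bochner} follows \cite{CGP13,Gue16,GT22,Dai26}, and its first conclusion is an orbifold version of generic nefness \cite{Ou23}. Our Fermat family is birational to the quotient of the product of a cyclic cover and a Fermat hypersurface by a cyclic group. Such quotients are classical \cite{SK79,Voi93}. An auxiliary variety of higher dimension is also used in \cite{OAI26}, for a question on fundamental groups and a boundary of coefficient $\frac12$. The non-projective case of our theorems relies on the preprint \cite{MWWZ}, and the projective case does not. We do not consider the results of \cite{Dai26} on semipositive $K_X$, nor those on fundamental groups, for which we refer to \cite{BF26}.

\section{Bochner principle}\label{sec Bochner}

\subsection{Setup and notation}

Varieties are normal and connected, and boundaries are effective $\Q$-divisors. A \emph{cover} is a finite surjective morphism. A quasi-\'etale cover of a pair carries the pulled-back boundary, and a product of pairs carries the sum of the pulled-back boundaries. We write $n:=\dim X$ and $q(X):=h^0(X,\Omega^{[1]}_X)$. If $(X,\Delta)$ is projective and klt, then $q(X)=h^1(X,\cO_X)$ by \cite{GKKP11} and the rationality of the singularities.

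We set $X^\circ:=X_\reg\setminus\Supp\Delta$, and we let $X^*$ be the open set where $X$ and $\Supp\Delta$ are smooth. Its complement has codimension at least $2$. Near a point of $X^*$ where $\Delta=a\{z_1=0\}$, the \emph{cone coframe} is
$$z_1^{-a}dz_1,\ dz_2,\ \dots,\ dz_n.$$
A \emph{cone metric} is a metric locally quasi-isometric to the one making this coframe orthonormal. On a log smooth pair, we use the coframe $(z_i^{-a_i}dz_i)_i$ in the same way.

\begin{defi}\label{def tensors}
Let $\gamma:X_\gamma\to X$ be a cover. An \emph{adapted tensor} of order $m$ is a holomorphic section of $(\gamma^*\Omega^1_X)^{\otimes m}$ over $\gamma^{-1}(X^\circ)$ whose coefficients in the cone coframes are locally bounded on $\gamma^{-1}(X^*)$. The symmetric ones form a graded algebra $\cA(X,\Delta,\gamma)$. When $\gamma$ is the identity, we speak of \emph{orbifold tensors} and write $\cA(X,\Delta)$. We set
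$$q^+(X,\Delta):=\sup_\gamma\dim\cA_1(X,\Delta,\gamma).$$
\end{defi}

These are Campana's orbifold tensors, see \cite{CGP13}, and $q^+$ is the augmented irregularity studied in \cite{KRT26} for standard coefficients. We have $\cA_m(X,0)=H^0(X,\Sym^{[m]}\Omega^{[1]}_X)$. The boundedness of an orbifold tensor is a condition on the orders of the poles of its coefficients. It can therefore be checked at general points of $\Delta$, and on a log smooth pair it then holds at the crossings too.

Assume that $X$ is projective, and let $\cQ\subset\Omega^{[1]}_X$ be a saturated subsheaf of rank $p$. A prime divisor is \emph{$\cQ$-invariant} if its conormal line at a general point lies in $\cQ$. Let $\Delta_\cQ\leq\Delta$ be the sum of the $\cQ$-invariant components of $\Delta$, with their coefficients. For $H$ ample, we set
$$\deg_H\cQ:=(c_1(\cQ)+\Delta_\cQ)\cdot H^{n-1}.$$

To interpret this number, choose an \emph{adapted} Galois cover $\gamma$, meaning that $\gamma^*\Delta$ is integral. The cone coframes generate a reflexive sheaf $\Omega_\gamma$ on $X_\gamma$, and adapted tensors are the sections of its reflexive tensor powers. The Galois-invariant saturated subsheaves of $\Omega_\gamma$ are the saturations $\cQ_\gamma$ of the pull-backs of the sheaves $\cQ$, and
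$$c_1(\cQ_\gamma)=\gamma^*(c_1(\cQ)+\Delta_\cQ).$$
Indeed, near a general point of an invariant component, $\cQ$ has a frame $dz_1+z_1\alpha_1,\alpha_2,\dots,\alpha_p$ such that $\alpha_2,\dots,\alpha_p$ restrict to independent forms on the component. Multiplying the first element by $z_1^{-a}$ gives a frame of $\cQ_\gamma$. Along any other component, a frame of $\cQ$ restricts to independent forms and is already a frame of $\cQ_\gamma$.

\begin{defi}\label{def pieces}
Let $(X,\Delta)$ be a projective klt pair.\\
$(i)$ It is \emph{slope rationally connected (sRC)} if $\deg_H\cQ<0$ for every ample $H$ and every non-zero saturated $\cQ\subset\Omega^{[1]}_X$. A point is sRC.\\
$(ii)$ It is an \emph{irreducible Calabi--Yau pair} if $n>0$, $K_X+\Delta\sim_\Q0$, $\wq(X)=0$, and on every quasi-\'etale cover we have $\deg_H\cQ<0$ for every ample $H$ and every saturated $\cQ$ of rank $0<p<n$.
\end{defi}

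The next lemma shows in particular that $(i)$ implies slope rational connectedness as defined in \cite{Cam16,CCM21}.

\begin{lemm}\label{vanishing}
Let $X$ be projective, let $\Delta$ have coefficients in $[0,1)$, and let $H$ be ample. Assume that $\deg_H\cQ<0$ for all $\cQ\neq0$. Then there is no non-zero adapted tensor of positive order on any cover. Moreover, if $\gamma$ is adapted and $A$ is a line bundle on $X$, then $H^0(X_\gamma,\Omega_\gamma^{[\otimes m]}\otimes\gamma^*A)=0$ for $m\gg0$.
\end{lemm}

\begin{proof}
Every cover is dominated by an adapted Galois cover $\gamma$. The maximal destabilizing subsheaf of $\Omega_\gamma$ with respect to $\gamma^*H$ is Galois-invariant, so $\mu_{\max}(\Omega_\gamma)<0$. Both claims follow from the equality $\mu_{\max}(\Omega_\gamma^{[\otimes m]})=m\,\mu_{\max}(\Omega_\gamma)$.
\end{proof}

Finally, let $(X,\Delta)$ be a projective klt pair with $K_X+\Delta\sim_\Q0$. A generator $\tau$ of $r(K_X+\Delta)$ defines a measure $|\tau|^{2/r}$ of finite mass. By \cite{EGZ09}, every ample class contains a unique positive current $\omega$ with bounded potentials such that $\omega^n$ is proportional to this measure. It is a Ricci-flat K\"ahler metric on $X^\circ$, and it is a cone metric on $X^*$ by \cite[\S6.2]{GP16}. We call it the \emph{singular Ricci-flat metric}. By uniqueness, it is compatible with products, and with pull-back by covers $\gamma:(X_1,\Delta_1)\to(X,\Delta)$ of pairs such that $K_{X_1}+\Delta_1=\gamma^*(K_X+\Delta)$.

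\subsection{Bochner principle for orbifold tensors}

\begin{prop}\label{Bochner}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef, and let $H$ be ample.\\
$(i)$ Every saturated subsheaf $\cQ\subset\Omega^{[1]}_X$ satisfies $\deg_H\cQ\leq0$.\\
$(ii)$ If $K_X+\Delta\sim_\Q0$, then every orbifold tensor is parallel on $X^\circ$ for the singular Ricci-flat metric $\omega\in c_1(H)$.
\end{prop}

\begin{proof}
We omit the factors $2\pi$. Let $\pi:\hX\to X$ be a log resolution which is an isomorphism over $X^*$. We write
$$K_{\hX}+\hD+\sum_je_jE_j=\pi^*(K_X+\Delta),$$
where $\hD=\sum a_iD_i$ is the strict transform of $\Delta$, the $E_j$ are exceptional and $e_j<1$.

In both cases we construct a line bundle $L$ on $\hX$ and a non-zero holomorphic section $\sigma$ of $(\cO\oplus(\Omega^1_{\hX})^{\otimes m})\otimes L^{-1}$ over $\hX\setminus\Supp\hD$, bounded for the cone metrics along $\hD$.
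\begin{itemize}
\item For $(i)$, let $p>0$ be the rank of $\cQ$ and choose $N$ such that $N\Delta_\cQ$ is integral. We take for $\sigma$ the $N$-th power of the inclusion $\det\cQ\subset(\Omega^1_X)^{\otimes p}$. We take for $L$ the strict transform of $N(c_1(\cQ)+\Delta_\cQ)$ minus a large multiple of $\sum E_j$. Then $L\cdot(\pi^*H)^{n-1}=N\deg_H\cQ$.
\item For $(ii)$, let $\tau$ be an orbifold tensor. We take $\sigma=(1,\tau)$ and $L=\cO(-l\sum E_j)$ with $l\gg0$. Then $L\cdot(\pi^*H)^{n-1}=0$.
\end{itemize}

\medskip\noindent
\textbf{Step 1 : Cone metrics on the resolution}\\
Fix a K\"ahler form $\ho$ on $\hX$ and a smooth semipositive form $\omega_0\in c_1(\pi^*H)$. Fix smooth metrics on $L$, $\cO(D_i)$ and $\cO(E_j)$, with curvatures $\theta_L$, $\theta'_i$ and $\theta_j$, such that the canonical sections $s'_i$ and $s_j$ have norm at most $1$. By nefness, for every $t\in(0,1)$ there is a smooth form $\kappa_t\geq-t\ho$ in the class of $-\pi^*(K_X+\Delta)$. In case $(ii)$, we take $\kappa_t=0$. Let $dV_t$ be the volume form of mass $1$ with Ricci form $\kappa_t+\sum a_i\theta'_i+\sum e_j\theta_j$. By \cite[Thm.~A]{GP16}, for $\varepsilon\in(0,1)$ there is a cone metric $\omega_{t,\varepsilon}=\omega_0+t\ho+\ddc\varphi_{t,\varepsilon}$ along $\hD$, with $\varphi_{t,\varepsilon}$ bounded and $\sup\varphi_{t,\varepsilon}=0$, such that
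\begin{equation}\label{MA}
\omega_{t,\varepsilon}^n=\frac{c_{t,\varepsilon}\,dV_t}{\prod_i|s'_i|^{2a_i}\prod_j(|s_j|^2+\varepsilon^2)^{e_j}}
\end{equation}
for a normalizing constant $c_{t,\varepsilon}$. Outside $\hD$, we have $\Ric\omega_{t,\varepsilon}=\kappa_t+\sum e_j\theta_{j,\varepsilon}$, where
$$\theta_{j,\varepsilon}:=\theta_j+\ddc\log(|s_j|^2+\varepsilon^2)=\chi_{j,\varepsilon}\theta_j+\beta_{j,\varepsilon},\qquad\chi_{j,\varepsilon}:=\frac{\varepsilon^2}{|s_j|^2+\varepsilon^2},\quad\beta_{j,\varepsilon}\geq0.$$
Hence, for a constant $C$ independent of $t$ and $\varepsilon$,
$$\Ric\omega_{t,\varepsilon}\geq-\alpha_{t,\varepsilon},\qquad\alpha_{t,\varepsilon}:=t\ho+C\sum_j(\chi_{j,\varepsilon}\ho+\beta_{j,\varepsilon})\geq0.$$

\medskip\noindent
\textbf{Step 2 : The negative part of the Ricci curvature}\\
Fix $t$. The right-hand sides of \eqref{MA} are bounded in $L^{1+c}$ for some $c>0$, so the potentials $\varphi_{t,\varepsilon}$ are bounded uniformly in $\varepsilon$ by Ko\l odziej's estimate. The Chern--Levine--Nirenberg inequality gives $\int(-\log|s_j|^2)\,\ho\wedge\omega_{t,\varepsilon}^{n-1}\leq C_t$. So the set $\{|s_j|^2<\varepsilon\}$ has mass at most $C_t/|\log\varepsilon|$ for $\ho\wedge\omega_{t,\varepsilon}^{n-1}$. Outside this set, $\chi_{j,\varepsilon}\leq\varepsilon$. Thus
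$$\int\chi_{j,\varepsilon}\,\ho\wedge\omega_{t,\varepsilon}^{n-1}\underset{\varepsilon\to0}{\longrightarrow}0.$$
Since the potentials are bounded, we also have
$$\int\beta_{j,\varepsilon}\wedge\omega_{t,\varepsilon}^{n-1}=E_j\cdot[\omega_0+t\ho]^{n-1}-\int\chi_{j,\varepsilon}\theta_j\wedge\omega_{t,\varepsilon}^{n-1}.$$
The intersection number is $O(t)$ because $E_j$ is exceptional. We can therefore choose $\varepsilon(t)\leq t$ such that $\omega_t:=\omega_{t,\varepsilon(t)}$ and $\alpha_t:=\alpha_{t,\varepsilon(t)}$ satisfy $\int\alpha_t\wedge\omega_t^{n-1}\to0$ as $t\to0$.

\medskip\noindent
\textbf{Step 3 : The Bochner formula}\\
We compute norms and covariant derivatives with $\omega_t$. For $\delta>0$, set $u:=\log(|\sigma|^2+\delta)$ and
$$b_{t,\delta}:=\frac{|\sigma|^2|D\sigma|^2-|\langle D\sigma,\sigma\rangle|^2}{(|\sigma|^2+\delta)^2}\geq0.$$
The mean curvature of $(\Omega^1_{\hX})^{\otimes m}$ is $-\Ric\omega_t$ acting as a derivation, and the eigenvalues of $\Ric\omega_t$ are at least $-\tr_{\omega_t}\alpha_t$. Hence, outside $\hD$,
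$$\tr_{\omega_t}\ddc u\geq b_{t,\delta}+\frac{|\sigma|^2}{|\sigma|^2+\delta}\left(\tr_{\omega_t}\theta_L-m\tr_{\omega_t}\alpha_t\right).$$
The function $u$ is bounded. The last term is also bounded, since $\omega_t$ dominates a multiple of $\ho$. For a cone metric, there are cut-off functions $0\leq\psi_l\leq1$, compactly supported outside $\hD$ and tending to $1$, such that $\int|\tr_{\omega_t}\ddc\psi_l|\,\omega_t^n\to0$ \cite[\S9]{CGP13}. We multiply by $\psi_l$ and integrate by parts. Letting $l\to\infty$ and then $\delta\to0$, we obtain
\begin{equation}\label{Bochner inequality}
\frac1n\int b_{t,0}\,\omega_t^n+L\cdot[\omega_0+t\ho]^{n-1}\leq m\int\alpha_t\wedge\omega_t^{n-1}.
\end{equation}

\medskip\noindent
\textbf{Step 4 : Passage to the limit}\\
When $t\to0$, inequality \eqref{Bochner inequality} gives $L\cdot(\pi^*H)^{n-1}\leq0$, which proves $(i)$.

In case $(ii)$, it gives $\int b_{t,0}\,\omega_t^n\to0$. Now $dV_t$ does not depend on $t$. So the densities in \eqref{MA} are uniformly bounded in $L^{1+c}$, their logarithms are differences of uniformly quasi-psh functions, and they converge smoothly on $X^\circ$. The uniform estimate of \cite{EGZ08}, the Laplacian estimate of \cite[App.~B]{BBEGZ19} and Evans--Krylov theory show that the potentials are uniformly bounded and relatively compact in $\mathcal{C}^\infty_{\mathrm{loc}}(X^\circ)$. By uniqueness of $\omega$, we get $\omega_t\to\omega$ locally smoothly on $X^\circ$. By Fatou's lemma, $|\sigma|^2|D\sigma|^2=|\langle D\sigma,\sigma\rangle|^2$ for the metric $\omega$. So $(0,D\tau)$ is proportional to $(1,\tau)$, which means that $D\tau=0$.
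\end{proof}

\subsection{Subsheaves of degree zero}

\begin{lemm}\label{numerically trivial}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef, and assume that $\deg_H\cQ=0$ for some ample $H$. Then there is a small $\Q$-factorialization $\mu:X_1\to X$ on which the strict transform $L$ of $c_1(\cQ)+\Delta_\cQ$ is numerically trivial.
\end{lemm}

\begin{proof}
We may assume that $n\geq2$. Take a small $\Q$-factorialization $(X_0,\Delta_0)$, and an effective divisor $D$ on $X_0$ which is $\Q$-linearly equivalent over $X$ to $-c_1(\cQ)-\Delta_\cQ$. For small rational $\delta>0$, the pair $(X_0,\Delta_0+\delta D)$ is klt and has a good minimal model $\mu:X_1\to X$ over $X$ \cite{BCHM10}. Then $\mu$ is small and $-L$ is $\mu$-semiample. Set $A:=\mu^*H$. For small $\varepsilon>0$, the class $A':=A-\varepsilon L$ is nef and big.

We have $L\cdot A^{n-1}=0$ by assumption. We have $L\cdot A'^{\,n-1}\leq0$ by Proposition~\ref{Bochner} on $X_1$ and continuity. The Khovanskii--Teissier inequalities give
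$$A^n=A^{n-1}\cdot A'\geq(A^n)^{\frac{n-1}n}(A'^{\,n})^{\frac1n},\qquad A'^{\,n}\geq A'^{\,n-1}\cdot A\geq(A'^{\,n})^{\frac{n-1}n}(A^n)^{\frac1n}.$$
Hence $A^n=A'^{\,n}$ and all these inequalities are equalities. For nef and big classes, equality forces proportionality \cite[Thm.~D]{BFJ09}. So $A'\equiv A$.
\end{proof}

\section{Reduction to vanishing augmented irregularity}

A \emph{locally constant fibration} over a variety $Y_0$, with fiber $(F,\Delta_F)$, is the quotient of $Y_0^{\mathrm{univ}}\times(F,\Delta_F)$ by the diagonal action given by a representation $\rho:\pi_1(Y_0)\to\Aut(F,\Delta_F)$. An ICY (resp.\ IHS) variety has dimension at least $2$, canonical singularities and trivial canonical class, and on each of its quasi-\'etale covers the algebra of reflexive forms is generated by a volume form (resp.\ a symplectic form). We use the following known results.

\begin{theo}\label{known}
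$(a)$ \textup{\cite[Thm.~1.1]{MW25}, \cite[Thm.~1.1]{MWWZ}} A compact K\"ahler klt pair with nef anti-log canonical class has a quasi-\'etale cover which is a locally constant fibration, with rationally connected fiber, over a compact K\"ahler klt variety $Y_0$ with $K_{Y_0}\equiv0$.\\
$(b)$ \textup{\cite{Dru18,GGK19,HP19,BGL22}} A compact K\"ahler klt variety $Y_0$ with $K_{Y_0}\equiv0$ has a quasi-\'etale cover which is a product of a torus and of ICY and IHS varieties.\\
$(c)$ If moreover $\wq(Y_0)=0$, then every finite-dimensional complex representation of $\pi_1(Y_{0,\reg})$ has finite image.
\end{theo}

Let us give the references for $(c)$. By \cite[Thm.~1.5 and \S8.1]{GKP16}, a projective klt pair has a \emph{maximally quasi-\'etale} cover $X_1$, for which every linear representation of $\pi_1(X_{1,\reg})$ factors through $\pi_1(X_1)$. For projective $Y_0$, statement $(c)$ is \cite[Thm.~I]{GGK19} applied to this cover. In general, $Y_0$ has a locally trivial deformation to a projective variety \cite[Thm.~B]{BGL22}. Such a deformation preserves $\pi_1(Y_{0,\reg})$, and hence also $\wq(Y_0)$.

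Let $(F,\Delta_F)$ be a projective pair and $T=\C^q/\Lambda$ a torus. Let $\lambda\mapsto\xi_\lambda$ be an additive map from $\Lambda$ to a space of commuting vector fields on $F$ tangent to $\Supp\Delta_F$. We call the locally constant fibration over $T$ defined by $\rho(\lambda)=\exp\xi_\lambda$ a \emph{suspension} of $(F,\Delta_F)$. Vector fields lift to quasi-\'etale covers. Hence \emph{every quasi-\'etale cover $F'\to F$ induces a quasi-\'etale cover of the suspension, which is a suspension of $F'$ over the same torus.}

The following normal form is close to \cite[Thm.~6.1]{IMM24} and \cite[Cor.~1.3]{MWWZ}.

\begin{lemm}\label{normal form}
Let $(X,\Delta)$ be a compact K\"ahler klt pair with $-(K_X+\Delta)$ nef. It has a quasi-\'etale cover $Y\times(P,\Delta_P)$, where $Y$ is a product of ICY and IHS varieties and $P$ is a suspension over a torus of dimension $\wq(X)$. The fiber $(F,\Delta_F)$ is a rationally connected projective klt pair, with $-(K_F+\Delta_F)$ nef and $\wq(F)=0$.
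\end{lemm}

\begin{proof}
By $(a)$ and $(b)$, we may assume that $X$ is locally constant over $T\times Y$, with monodromy $\rho$. The fiber $F$ is K\"ahler and rationally connected, with rational singularities. So it is projective and $h^1(\cO_F)=h^2(\cO_F)=0$. The $\rho$-invariant part of $H^2(F,\mathbb{R})$ is a rational subspace. It contains a K\"ahler class, hence an ample class. So $\rho$ takes values in a linear algebraic group.

By $(c)$, the group $\rho(\pi_1(Y))$ is finite. We make it trivial by taking \'etale covers of the factors of $Y$. After an isogeny of $T=\C^q/\Lambda$, the Zariski closure of $\rho(\Lambda)$ is connected and commutative. Choosing logarithms in this group of the images of a basis of $\Lambda$, we get $X=Y\times P$ with $P$ a suspension.

The variety $F$ has no reflexive form of positive degree \cite[Thm.~5.1]{GKKP11}, so $q(Y\times P)=\dim T$. The construction applies to every quasi-\'etale cover of $X$, so $\wq(X)\leq n$. If we start from a cover with $q=\wq(X)$, we get $\dim T=\wq(X)$.

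Finally, let $F'\to F$ be a quasi-\'etale cover and $P'\to P$ the induced cover. Flows act trivially on $H^0(F',\Omega^{[1]}_{F'})\subset H^1(F',\C)$, so these forms descend from $\C^q\times F'$ to $P'$. Hence $\dim T+q(F')\leq q(P')\leq\wq(X)$, and $q(F')=0$.
\end{proof}

\begin{lemm}\label{linear representations}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef and $\wq(X)=0$. Then every finite-dimensional complex representation of $\pi_1(X_\reg)$ has finite image.
\end{lemm}

\begin{proof}
On a maximally quasi-\'etale cover $X_1$, the representation comes from $\pi_1(X_1)$. By Lemma~\ref{normal form}, $X_1$ has a cover $Y\times F$, and the image of $\pi_1(Y\times F)$ has finite index in $\pi_1(X_1)$. A resolution of $F$ is simply connected, hence so is $F$. We conclude by $(c)$.
\end{proof}

\section{Splitting along a subsheaf of degree zero}

\subsection{A family of Fermat hypersurfaces}

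The \emph{kernel} of a form at a point is the space of tangent vectors whose contraction with it vanishes. We denote by $\cQ^\perp\subset\mathcal{T}_X$ the annihilator of $\cQ$.

\begin{prop}\label{Fermat}
Let $(X,\Delta)$ be a $\Q$-factorial projective klt pair, and let $\cQ\subset\Omega^{[1]}_X$ be saturated of rank $p>0$. Set $B:=\Delta_\cQ$ and $C:=\Delta-B$, and assume that $c_1(\cQ)+B\sim_\Q0$. Then there are a projective variety $\wX$ and a surjective morphism $g:\wX\to X$, with fibers of dimension $d\geq2$, with the following properties.\\
$(i)$ Over $X^\circ$, the map $g$ is smooth, with connected and simply connected fibers. Over $X^*$, it is smooth at the general point of every fiber.\\
$(ii)$ The pair $(\wX,g^*C)$ is klt, and $K_{\wX}+g^*C\sim_\Q g^*(K_X+\Delta)$.\\
$(iii)$ There is a non-zero form $\widetilde\sigma\in H^0(\wX,\Omega^{[p+d]}_{\wX})$ whose kernel at a general point is mapped isomorphically onto $\cQ^\perp$ by $dg$.
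\end{prop}

\begin{proof}
\textbf{Step 1 : Construction}\\
Choose a non-zero rational section $\sigma_0$ of $\det\cQ\subset\Omega^{[p]}_X$, and let $-M$ be its divisor. Choose $N\geq4$ and a rational function $h$ such that $NB$ is integral and $\dv h=NB-NM$. Since $M$ is $\Q$-Cartier, the graded algebra $\cR:=\bigoplus_{l\geq0}\cO_X(lM)\,x_0^l$ is finitely generated. It contains $hx_0^N$. We let $\wX$ be the normalization of the component dominating $X$ of
$$\Proj_X\ \cR[x_1,\dots,x_{N-1}]\big/\big(hx_0^N+x_1^N+\dots+x_{N-1}^N\big).$$
Locally on $X$, the algebra $\cR$ is finite over a polynomial ring in one variable, and the equation is monic in $x_{N-1}$. So the fibers of $g$ have dimension $d:=N-2$. In particular, $g^{-1}(X\setminus X^*)$ has codimension at least $2$.

On a small open set $U\subset X^*$, write $M=\dv e$ and set
$$y_0:=e^{-1}x_0,\qquad s:=he^N,\qquad\sigma:=e\sigma_0.$$
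Then $s$ is an equation of $NB$ and $\sigma$ generates $\det\cQ$. Over $U$, our scheme is the hypersurface
$$\{s\,y_0^N+x_1^N+\dots+x_{N-1}^N=0\}\subset U\times\PP^{N-1}.$$
Its fibers are irreducible, and it is smooth over $U$ outside $\{s=x_1=\dots=x_{N-1}=0\}$. This set has codimension $N-1$ in the hypersurface, which is therefore normal and equal to $g^{-1}(U)$.

Let $\Phi:=\{u_0^N+x_1^N+\dots+x_{N-1}^N=0\}\subset\PP^{N-1}$ be the Fermat hypersurface, which is simply connected. Where $s\neq0$, a branch of $s^{1/N}$ identifies the family with a product with fiber $\Phi$, through
\begin{equation}\label{trivialization}
u_0=s^{1/N}y_0=h^{1/N}x_0.
\end{equation}
This proves $(i)$.

Let $\eta$ be the pull-back by \eqref{trivialization} of the holomorphic volume form of $\Phi$. It is a multivalued $d$-form on $g^{-1}(X^\circ)$. In the chart $x_1=1$, $x_{N-1}\neq0$, it reads
\begin{equation}\label{eta}
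\eta=\frac{du_0\wedge dx_2\wedge\dots\wedge dx_{N-2}}{x_{N-1}^{N-1}}
=s^{1/N}\Big(dy_0+\frac{y_0}{N}\frac{ds}{s}\Big)\wedge\frac{dx_2\wedge\dots\wedge dx_{N-2}}{x_{N-1}^{N-1}}.
\end{equation}
Multiplying the branch of $s^{1/N}$ by a root of unity multiplies $\eta$ by the same root.

\medskip\noindent
\textbf{Step 2 : Singularities of the total space}\\
Over $X^*$, formula \eqref{eta} shows that the relative form induced by $\eta$ is $s^{1/N}$ times a generator of $K_{\wX/X}$, namely the Poincar\'e residue. So $\eta^{\otimes N}$ defines a section of $NK_{\wX/X}$ over $g^{-1}(X^*)$, with divisor $Ng^*B$.

Let $r$ be a sufficiently divisible multiple of $N$. Let $\tau$ be a generator of $r(K_X+\Delta)$ near an arbitrary point of $X$, viewed as a pluricanonical form with divisor $-r\Delta$. Then $\widetilde\tau:=g^*\tau\otimes\eta^{\otimes r}$ is a pluricanonical form with divisor
$$-rg^*\Delta+rg^*B=-rg^*C.$$
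Hence $r(K_{\wX}+g^*C)$ is Cartier, generated by $\widetilde\tau$, and linearly equivalent to $rg^*(K_X+\Delta)$.

A pair is klt if and only if the measures defined by such local generators have locally finite mass, as one sees on a log resolution. Over a small neighborhood $U$ of the given point, Fubini's theorem gives
$$\int_{g^{-1}(U\cap X^\circ)}|\widetilde\tau|^{2/r}=\int_\Phi|\eta|^2\cdot\int_{U\cap X^\circ}|\tau|^{2/r}<\infty.$$
This proves $(ii)$.

\medskip\noindent
\textbf{Step 3 : The holomorphic form}\\
We set
$$\widetilde\sigma:=g^*(h^{-1/N}\sigma_0)\wedge\eta=g^*(s^{-1/N}\sigma)\wedge\eta,$$
with the same branch as in \eqref{trivialization}. This form depends neither on the branch nor on $e$, and it is holomorphic over $X^*\setminus\Supp B$. By \eqref{eta},
$$\widetilde\sigma=\sigma\wedge\Big(dy_0+\frac{y_0}{N}\frac{ds}{s}\Big)\wedge\frac{dx_2\wedge\dots\wedge dx_{N-2}}{x_{N-1}^{N-1}}.$$
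Let $\{z_1=0\}$ be a component of $B$. It is $\cQ$-invariant, so $\sigma\wedge dz_1$ is divisible by $z_1$, and $\sigma\wedge\frac{ds}{s}$ is holomorphic. Thus $\widetilde\sigma$ is holomorphic in codimension one, and it is a reflexive form. In a local trivialization $U\times\Phi$, its kernel is $\cQ^\perp\times\{0\}$. This proves $(iii)$.
\end{proof}

\subsection{The splitting theorem}

\begin{theo}\label{splitting}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef and $\wq(X)=0$. Let $\cQ\subset\Omega^{[1]}_X$ be a non-zero saturated subsheaf with $\deg_H\cQ=0$ for some ample $H$. Then there is a quasi-\'etale cover
$$(X',\Delta')\simeq(Z,\Delta_Z)\times(S,\Delta_S)$$
such that $K_Z+\Delta_Z\sim_\Q0$ and $\cQ$ pulls back to the cotangent sheaf of the factor $Z$. Both factors are klt, with nef anti-log canonical class and vanishing augmented irregularity.
\end{theo}

\begin{proof}
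We write $\Delta=B+C$ with $B=\Delta_\cQ$. Let $\mu:X_1\to X$ be given by Lemma~\ref{numerically trivial}. It is an isomorphism over $X_\reg$. Since $q(X_1)=q(X)=0$, the numerically trivial divisor $c_1(\cQ)+B$ is torsion on $X_1$. Proposition~\ref{Fermat} provides $g:\wX\to X_1$ and $\widetilde\sigma$. The pair $(\wX,g^*C)$ is klt and $-(K_{\wX}+g^*C)$ is nef.

\medskip\noindent
\textbf{Step 1 : Quasi-\'etale covers of $\wX$}\\
Let $\wX'\to\wX$ be a quasi-\'etale cover, and let
$$\wX'\overset{g'}{\longrightarrow}X'\longrightarrow X$$
be the Stein factorization of $\wX'\to X$. Every prime divisor $D'\subset X'$ is dominated by a prime divisor of $\wX'$. At the general point of the latter, the map $\wX'\to X$ is smooth, by Proposition~\ref{Fermat}$(i)$. So $X'\to X$ is unramified along $D'$, and $g'$ has local sections near the general point of $D'$. In particular, $X'\to X$ is quasi-\'etale.

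By purity, $\wX'\to\wX$ is \'etale over $g^{-1}(X^\circ)$. So $g'$ is smooth with simply connected fibers over the preimage of $X^\circ$. There, every reflexive $1$-form on $\wX'$ is the pull-back of a $1$-form. The local sections show that the latter is holomorphic in codimension one on $X'$. Hence $q(\wX')=q(X')=0$, and therefore $\wq(\wX)=0$.

\medskip\noindent
\textbf{Step 2 : Splitting of the total space}\\
By Lemma~\ref{normal form}, we can choose $\wX'=F\times\prod_{j\in J}Y_j$, where $F$ is rationally connected, the $Y_j$ are ICY or IHS, and the boundary is pulled back from $F$. The variety $F$ has no reflexive form of positive degree. So the pull-back of $\widetilde\sigma$ is a polynomial in the volume forms and the symplectic forms of the $Y_j$.

At a general point, its kernel thus contains $TF$. It is also invariant under the product of the special linear or symplectic groups of the tangent spaces $TY_j$. These spaces are irreducible and pairwise non-isomorphic representations of this product. Hence the kernel is $TF\oplus\bigoplus_{j\notin I}TY_j$ for some $I\subset J$. We write
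$$\wX'=W\times W',\qquad W:=\prod_{j\in I}Y_j,\qquad W':=F\times\prod_{j\notin I}Y_j.$$
The kernel of $\widetilde\sigma$ is $TW'$, and the boundary is pulled back from $W'$.

\medskip\noindent
\textbf{Step 3 : Descent}\\
We descend the product as in \cite[Lemma~4.6]{Dru18}. Let $A$ be a very ample line bundle on $X'$. Since $h^1(W,\cO_W)=0$, we have $g'^*A\simeq A_W\boxtimes A_{W'}$. Both factors are restrictions of $g'^*A$, so they are globally generated. Let $W\to Z$ and $W'\to S$ be the associated morphisms with connected fibers onto normal varieties. Their product and $g'$ are both the morphism with connected fibers defined by $g'^*A$. So $X'=Z\times S$. By Proposition~\ref{Fermat}$(iii)$, the pull-back of $\cQ^\perp$ is $dg'(TW')=TS$ at a general point. Hence $\cQ$ pulls back to the cotangent sheaf of $Z$.

The components of the pull-back of $B$ are invariant, hence tangent to $TS$. So this pull-back is $\Delta_Z\times S$ for some divisor $\Delta_Z$. Each component of the pull-back of $C$ is the image of a component $W\times D$ of the boundary of $\wX'$. So this pull-back is $Z\times\Delta_S$ for some divisor $\Delta_S$.

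We now restrict to the general fibers of the two projections. The relation $c_1(\cQ)+B\sim_\Q0$ gives $K_Z+\Delta_Z\sim_\Q0$, and both factors are klt with nef anti-log canonical class. Finally, $\wq(Z)$ and $\wq(S)$ are at most $\wq(X)=0$.
\end{proof}

\section{Structure of klt pairs with nef anti-log canonical class}

\begin{proof}[Proof of Theorem~\ref{B}]
\textbf{Step 1 : The projective case with $\wq(X)=0$}\\
We show by induction on $n$ that some quasi-\'etale cover is the product of irreducible Calabi--Yau pairs and of one sRC pair. We may assume that $(X,\Delta)$ itself is of neither kind.

Since it is not sRC, Proposition~\ref{Bochner} gives $H$ and $\cQ\neq0$ with $\deg_H\cQ=0$. If $\cQ=\Omega^{[1]}_X$, then $K_X+\Delta\sim_\Q0$, by Lemma~\ref{numerically trivial} and $q(X)=0$. As the pair is not irreducible, some quasi-\'etale cover then carries a proper non-zero saturated subsheaf of degree zero. So in all cases, Theorem~\ref{splitting} gives a quasi-\'etale cover $(Z,\Delta_Z)\times(S,\Delta_S)$ whose factors have dimension less than $n$. We apply the induction hypothesis to both. The sRC factor obtained from $Z$ has trivial log canonical class, so it is a point. This proves the claim.

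By Theorem~\ref{known}$(b)$, we can replace the Calabi--Yau factors without boundary by products of ICY and IHS varieties.

\medskip\noindent
\textbf{Step 2 : The general case}\\
Let $Y\times P$ be given by Lemma~\ref{normal form}. We apply Step~1 to the fiber $(F,\Delta_F)$, and we replace $P$ by the induced cover. Thus $(F,\Delta_F)=(Z,\Delta_Z)\times(S,\Delta_S)$, where $Z$ is the product of all the Calabi--Yau factors and $(S,\Delta_S)$ is sRC. Each vector field $\xi_\lambda$ is the sum of a vector field on $Z$ and a vector field on $S$, both tangent to the boundaries.

The group $\Aut(Z,\Delta_Z)^\circ$ is trivial (compare \cite[Prop.~4.6]{Amb05}). Indeed, it is linear algebraic because $q(Z)=0$. If it were non-trivial, it would contain $\mathbb{G}_a$ or $\mathbb{G}_m$, hence a non-trivial element under whose iterates every point converges to a fixed point. But this element preserves the finite measure $|\tau|^{2/r}$ defined by a generator of $r(K_Z+\Delta_Z)$. This contradicts Poincar\'e recurrence.

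So the $\xi_\lambda$ are vector fields on $S$, and $P$ is the product of $(Z,\Delta_Z)$ and a suspension of $(S,\Delta_S)$. Moving the ICY and IHS factors of $Z$ into $Y$, we get the decomposition.

Finally, let $S'\to S$ be a quasi-\'etale cover. By Lemma~\ref{vanishing}, no quasi-\'etale cover of $S'$ has a non-zero reflexive form of positive degree. So in Lemma~\ref{normal form} applied to $S'$, the torus and the factor $Y$ are points. Hence $S'$ is rationally connected.
\end{proof}

With the notation of Theorem~\ref{B}, we set
$$(R',\Delta_{R'}):=Y\times\prod_i(Z_i,\Delta_i)\times T.$$
We have $K_{R'}+\Delta_{R'}\sim_\Q0$. Over a small open set $U\subset R'$, the pair $(X',\Delta')$ is isomorphic to $(U,\Delta_{R'})\times(S,\Delta_S)$.

\begin{lemm}\label{tensors from the base}
Let $f:(X,\Delta)\to(R,\Delta_R)$ be locally over $R$ a product with an sRC pair $(S,\Delta_S)$. Then every orbifold tensor on $(X,\Delta)$ is the pull-back of an orbifold tensor on $(R,\Delta_R)$.
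\end{lemm}

\begin{proof}
Over a small open set $U\subset R^\circ$, decompose the tensor according to $\Omega^1_{U\times S}=\Omega^1_U\oplus\Omega^1_S$, and expand it in a frame of $\Omega^1_U$. On each fiber, the coefficients are orbifold tensors on $(S,\Delta_S)$. Those of positive order vanish by Lemma~\ref{vanishing}, and those of order zero are constant. So the tensor comes from $R^\circ$. The local product structure along $\Delta_R$ gives the boundedness condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By purity, the cover $X'\to X$ of Theorem~\ref{B} is \'etale. So $R'$ and $S$ are smooth. Let $X''\to X$ be its Galois closure, with group $\Gamma$. Since $S$ is rationally connected, it is simply connected, and $\pi_1(X')\simeq\pi_1(R')$. Thus $X''=X'\times_{R'}R''$ for an \'etale cover $R''\to R'$. The fibration $f'':X''\to R''$ is again locally a product with $(S,\Delta_S)$.

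Let $\tau$ be the pull-back to $X''$ of a generator of $r(K_{R''}+\Delta_{R''})$, viewed as an orbifold tensor. At a general point, a tangent vector is vertical if and only if its contraction with $\tau$ vanishes. For $\phi\in\Gamma$, the tensor $\phi^*\tau$ comes from $R''$ by Lemma~\ref{tensors from the base}. So $d\phi$ preserves vertical vectors, and $\phi$ permutes the fibers of $f''$. Hence $\Gamma$ acts on $R''$. It preserves $\Delta_{R''}$, whose pull-back is the vertical part of the boundary.

This action is free. Indeed, if $\phi$ fixes a point of $R''$, it acts on a fiber isomorphic to $S$. Since $H^i(S,\cO_S)=0$ for $i>0$, it has a fixed point there, by the holomorphic Lefschetz formula. As $\Gamma$ acts freely on $X''$, we get $\phi=1$.

So $R:=R''/\Gamma$ is smooth, and $\Delta_{R''}$ descends to a klt boundary $\Delta_R$ with $K_R+\Delta_R\sim_\Q0$. Locally over $R$, the induced map $f:(X,\Delta)\to(R,\Delta_R)$ is isomorphic to $f''$.
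\end{proof}

\section{Holonomy of the irreducible pieces}

In this section, $(Z,\Delta)$ is an irreducible Calabi--Yau pair of dimension $n$, with a singular Ricci-flat metric $\omega$. We let $V$ be the cotangent space at a point of $Z^\circ$, and $G\subset\Un(V)$ the closure of the holonomy group of $(Z^\circ,\omega)$. Let $\fg\subset\mathfrak{gl}(V)$ be the complexified Lie algebra of $G$. A generator of $r(K_Z+\Delta)$ is parallel, so $\fg\subset\mathfrak{sl}(V)$.

A \emph{meridian} is a loop in $Z^\circ$ which turns once around a component of $\Delta$ near a general point. The meridians generate the kernel of the surjection $\pi_1(Z^\circ)\to\pi_1(Z_\reg)$.

\begin{lemm}\label{meridians}
Consider a meridian around a component of coefficient $a\in(0,1)$.\\
$(i)$ If $G$ permutes the summands of a decomposition $V=\bigoplus V_i$ with $\dim V_i\geq2$ for all $i$, then the meridian preserves each $V_i$.\\
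$(ii)$ If $\omega$ is flat, then the holonomy along the meridian is conjugate to $\mathrm{diag}(e^{\pm2\pi\mathbf{i}a},1,\dots,1)$.
\end{lemm}

\begin{proof}
Consider a local cover $z_1=w^l$, with $la$ an integer. Up to a constant, the cone coframe becomes $w^{l(1-a)-1}dw,dz_2,\dots,dz_n$. It is the frame of a vector bundle $\cE$. The deck transformation $w\mapsto e^{2\pi\mathbf{i}/l}w$ acts on the fiber $\cE_0$ at the origin by $s=\mathrm{diag}(e^{-2\pi\mathbf{i}a},1,\dots,1)$. Since $\omega$ is a cone metric, the induced metric on $\cE$ and its inverse are bounded. Hence the parallel sections of $\cE$ and of $\mathrm{End}\,\cE$ on $\{w\neq0\}$ extend holomorphically.

$(i)$ For $l$ sufficiently divisible, the projectors onto the $V_i$ define single-valued parallel endomorphisms on $\{w\neq0\}$. They extend, and give a decomposition $\cE_0=\bigoplus V_{i,0}$ with $\dim V_{i,0}=\dim V_i$. The map $s$ permutes these summands as the meridian or its inverse does. If $s$ moved $V_{i,0}$, then $s-1$ would be injective on $V_{i,0}$. This is impossible, because $s-1$ has rank one.

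$(ii)$ The monodromy of $\cE$ around $\{w=0\}$ is unitary. Suppose that a multivalued parallel section $v\neq0$ has eigenvalue $e^{2\pi\mathbf{i}\lambda}$ with $0<\lambda<1$. Then $w^{-\lambda}v$ is single-valued and holomorphic, with norm comparable to $|w|^{-\lambda}$. It is unbounded and has a removable singularity, which is absurd. So the parallel sections are single-valued. They have constant norm, so evaluation at the origin identifies their space with $\cE_0$. This identification is equivariant, and the deck transformation acts on parallel sections as the meridian or its inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
\textbf{Step 1 : Irreducibility}\\
On a quasi-\'etale cover of $Z$, the cotangent bundle has no non-trivial parallel splitting over the preimage of $Z^\circ$. Indeed, the projectors would be holomorphic and bounded. On an adapted Galois cover, they would extend and give a Galois-invariant splitting $\Omega_\gamma=\cQ_\gamma\oplus\cQ'_\gamma$. Then $\deg_H\cQ+\deg_H\cQ'=0$, which contradicts Definition~\ref{def pieces}$(ii)$. In particular, $G$ acts irreducibly on $V$.

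\medskip\noindent
\textbf{Step 2 : The case where $\fg$ contains an element of rank one}\\
Let $\fn\neq0$ be the span of the elements of rank one of $\fg$. It is an ideal of $\fg$, it is normalized by $G$, and it is stable under taking adjoints. By Step~1, no non-zero vector is killed by $\fn$. So $V=\bigoplus V_i$, where the $V_i$ are non-trivial irreducible $\fn$-modules.

An element of rank one which preserves all the $V_i$ vanishes on all but one of them. Hence $\fn=\bigoplus\fn_i$ with $0\neq\fn_i\subset\mathfrak{sl}(V_i)$. It follows that $\dim V_i\geq2$ and that the $V_i$ are pairwise non-isomorphic. So $G$ permutes them. This permutation action is trivial on $G^\circ$, so it defines an action of $\pi_1(Z^\circ)$. By Lemma~\ref{meridians}$(i)$, it factors through $\pi_1(Z_\reg)$, and it becomes trivial on a quasi-\'etale cover. By Step~1, there is only one summand.

Thus $\fg\subset\mathfrak{sl}(V)$ is irreducible and contains an element of rank one. By a theorem of Cartan \cite{GQS67}, such a Lie algebra is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. So $G^\circ$ is $\SU(n)$ or $\Sp(n/2)$.

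\medskip
From now on, we assume that $\fg$ contains no element of rank one, and we prove that $G$ is finite.

\medskip\noindent
\textbf{Step 3 : Reflections of order at least $3$}\\
By the theorems of de Rham and Berger, the restricted holonomy group of a Ricci-flat K\"ahler manifold, complete or not, is a product of groups $\SU(n_i)$ and $\Sp(n_i/2)$ with $n_i\geq2$. These act in the standard way on orthogonal subspaces, and trivially on the complement (see \cite[\S\S4--5]{GGK19}). Each factor would give elements of rank one in $\fg$. So $\omega$ is flat, and its holonomy is a representation $\rho:\pi_1(Z^\circ)\to G$ with dense image.

Let $s$ be the image of a meridian around a component of coefficient $a\neq\frac12$. By Lemma~\ref{meridians}$(ii)$, it is a reflection of finite order, with eigenvalue $\zeta\neq\pm1$. The eigenvalues of $\mathrm{Ad}(s)$ on $\mathfrak{gl}(V)$ belong to $\{1,\zeta,\zeta^{-1}\}$. Since $\zeta\neq\zeta^{-1}$, the eigenvectors for the last two have rank one. As $\fg$ is $\mathrm{Ad}(s)$-stable, it is fixed pointwise. So $s$ lies in the centralizer $G_1$ of $G^\circ$ in $G$.

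Let $K\subset G_1$ be the subgroup generated by the $G$-conjugates of all these reflections. It is normal in $G$. The subgroup $G_1\cap G^\circ$ is central and of finite index in $G_1$, so $[G_1,G_1]$ is finite by Schur's theorem. The generators of $K$ have bounded order, so the image of $K$ in $G_1/[G_1,G_1]$ has finite exponent. Hence $K$ is a linear group of finite exponent, and it is finite by Burnside's theorem.

\medskip\noindent
\textbf{Step 4 : Reflections of order $2$}\\
Let $\overline\rho:\pi_1(Z^\circ)\to G/K$ be the induced representation. It suffices to show that its image is finite. The compact Lie group $G/K$ is linear. By Selberg's lemma, the image of $\overline\rho$ has a torsion-free normal subgroup of finite index. Its preimage defines a cover $\gamma:Z_1\to Z$ which is \'etale over $Z^\circ$.

Over a component of $\Delta$, the ramification index is the order of the image of the meridian under $\overline\rho$. It is $1$ if $a\neq\frac12$, and at most $2$ if $a=\frac12$. Therefore $\gamma^*(K_Z+\Delta)=K_{Z_1}+\Delta_1$ with $\Delta_1$ effective, and $(Z_1,\Delta_1)$ is klt with $K_{Z_1}+\Delta_1\sim_\Q0$.

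We apply Theorem~\ref{B} to this pair. The sRC factor is a point, so we get a quasi-\'etale cover $T\times(Z_2,\Delta_2)$ with $\wq(Z_2)=0$. Since $q(Z_2)=0$, the pull-back of the polarization is a sum of classes from the two factors. So the pull-back of $\omega$ is the product of a translation-invariant metric on $T$ and of the singular Ricci-flat metric of $(Z_2,\Delta_2)$, which is flat.

Let $Z^\dagger\subset T\times Z_2^\circ$ be the preimage of $Z^\circ$. The group $\pi_1(Z^\dagger)$ has finite index in $\pi_1(Z^\circ)$. By the description of the metric, the restriction of $\rho$ to it factors through the surjection $\pi_1(Z^\dagger)\to\pi_1(Z_2^\circ)$. Its image under $\overline\rho$ is torsion-free, while the meridians of $\Delta_2$ have images of finite order. So the restriction of $\overline\rho$ factors through $\pi_1(Z_{2,\reg})$. It has finite image by Lemma~\ref{linear representations}.
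\end{proof}

\section{Symmetric differentials}

\subsection{The algebra of symmetric differentials}

\begin{proof}[Proof of Theorem~\ref{A}]
We use the cover $(X',\Delta')$ of Theorem~\ref{B}. By Lemma~\ref{tensors from the base} and the K\"unneth formula,
\begin{equation}\label{Kunneth}
\cA(X',\Delta')=\cA(Y,0)\otimes\bigotimes_i\cA(Z_i,\Delta_i)\otimes\Sym H^0(T,\Omega^1_T).
\end{equation}

\medskip\noindent
\textbf{Step 1 : The factors}\\
For $n\geq2$, the groups $\SU(n)$ and $\Sp(n/2)$ are transitive on the unit sphere, so they have no non-constant invariant holomorphic polynomial.

We have $\cA(Y,0)=\C$. For projective $Y$, this is \cite[Thm.~11.1]{GGK19}, and the argument is the same in general. Symmetric differentials are parallel for a singular Ricci-flat metric \cite[Thm.~A]{CGGN22}. So they lie in the symmetric algebra of the flat subbundle fixed by the restricted holonomy. This subbundle has finite monodromy by Theorem~\ref{known}$(c)$, so it is spanned by $1$-forms on a quasi-\'etale cover. It is therefore zero, since $\wq(Y)=0$.

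By Proposition~\ref{Bochner}$(ii)$, the elements of $\cA(Z_i,\Delta_i)$ are parallel. If the holonomy group of $(Z_i,\Delta_i)$ is infinite, then Theorem~\ref{D} gives $\cA(Z_i,\Delta_i)=\C$. Let $I$ be the set of indices for which it is finite. For $i\in I$, the kernel of the holonomy representation defines a cover $Z_i^{\mathrm{hol}}\to Z_i$, which carries a parallel coframe over $Z_i^\circ$. Its elements have constant norm, so they are adapted $1$-forms. Every element of $\cA(Z_i,\Delta_i)$ is a polynomial in them with constant coefficients.

\medskip\noindent
\textbf{Step 2 : Proof of $(i)$}\\
Set $k:=\dim T+\sum_{i\in I}\dim Z_i\leq n$. Let $\gamma:X_\gamma\to X$ be any Galois cover which factors through
$$Y\times\prod_{i\notin I}Z_i\times\prod_{i\in I}Z_i^{\mathrm{hol}}\times P,$$
and let $\Gamma$ be its group. The forms of Step~1 and the $1$-forms of $T$ give adapted $1$-forms $v_1,\dots,v_k$ on $X_\gamma$, which are linearly independent at a general point $x$. By \eqref{Kunneth},
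$$\cA(X,\Delta,\gamma)^\Gamma=\cA(X,\Delta)\subset\C[v_1,\dots,v_k]\subset\cA(X,\Delta,\gamma).$$
Hence every $\sigma\in\cA(X,\Delta,\gamma)$ is integral over $\C[v_1,\dots,v_k]$.

Complete the $v_i$ to a holomorphic coframe $v_1,\dots,v_n$ near $x$, and choose coordinates $z_j$ there. Then $\cA(X,\Delta,\gamma)$ embeds in the polynomial ring $\C\{z\}[v_1,\dots,v_n]$. The derivations $\partial/\partial z_j$, and $\partial/\partial v_l$ for $l>k$, kill $\C[v_1,\dots,v_k]$. In characteristic zero, they also kill every element algebraic over this ring. So $\sigma\in\C[v_1,\dots,v_k]$, and
$$\cA(X,\Delta,\gamma)=\C[v_1,\dots,v_k].$$
Every cover of $X$ is dominated by such a cover $\gamma$, and the pull-back of adapted forms is injective. So $q^+(X,\Delta)=k$. The group $\Gamma$ acts linearly on the span of the $v_i$, and $\cA(X,\Delta)=\C[v_1,\dots,v_k]^\Gamma$.

\medskip\noindent
\textbf{Step 3 : Proof of $(ii)$}\\
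A reflexive symmetric differential on $X'$ is an orbifold tensor, so it comes from $R'$. It has no pole, so \eqref{Kunneth} remains true with all boundaries replaced by $0$.

Every non-zero saturated $\cQ\subset\Omega^{[1]}_{Z_i}$ satisfies $c_1(\cQ)\cdot H^{\dim Z_i-1}<0$. For a proper subsheaf, this number is at most $\deg_H\cQ<0$. For $\cQ=\Omega^{[1]}_{Z_i}$, we use $K_{Z_i}\sim_\Q-\Delta_i$ and $\Delta_i\neq0$. By Lemma~\ref{vanishing}, we get $\cA(Z_i,0)=\C$. Thus $\cA(X',0)=\Sym H^0(T,\Omega^1_T)$. The argument of Step~2 now applies to $\cA(X,0,\gamma)$, with $k=\dim T=\wq(X)$.
\end{proof}

\subsection{Analysis of the bound}

One cannot replace $q^+(X,\Delta)$ by $\wq(X)$ in Theorem~\ref{A}$(i)$. Indeed, $\PP^1$ with a klt boundary of degree $2$ has $\wq=0$, and it carries non-zero orbifold symmetric differentials.

Decomposition theorems are known to fail for log canonical pairs \cite{BFPT24,CG25}. We show that the numerical bound fails as well. Definition~\ref{def tensors} makes sense for $a=1$, where it gives logarithmic tensors.

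\begin{prop}\label{lc example}
There is a smooth projective fivefold $X$ with a reduced simple normal crossing divisor $\Delta$ such that $K_X+\Delta\sim0$, $q^+(X,\Delta)=2$ and
$$\dim\cA_3(X,\Delta)\geq5>\binom{3+2-1}{3}.$$
\end{prop}

\begin{proof}
Let $E$ be an elliptic curve, and let $A=E\times E$, with coordinates $z_1,z_2$. Let $L_1$, $L_2$ and $L_1\otimes L_2\otimes L_3$ be the pull-backs of $\cO_E(0)$ by the two projections and by the sum. The bundles $L_1$, $L_2$, $L_3$ have metrics whose curvatures are, up to a common constant,
$$dz_1\wedge d\bar z_1,\qquad dz_2\wedge d\bar z_2,\qquad dz_1\wedge d\bar z_2+dz_2\wedge d\bar z_1.$$
Let $X$ be the fiber product over $A$ of the three bundles $\PP(\cO\oplus L_j)$. Let $\Delta$ be the sum of the six divisors coming from the zero and infinity sections. Then $K_X+\Delta\sim0$.

Let $w_j$ be the tautological section of $L_j$ on $X\setminus\Delta$, and set $\theta_j:=\partial\log|w_j|^2$. The forms $dz_1,dz_2,\theta_1,\theta_2,\theta_3$ are a smooth frame of $\Omega^1_X(\log\Delta)$. For some $c\neq0$, we have
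$$\bar\partial\theta_1=c\,d\bar z_1\otimes dz_1,\quad\bar\partial\theta_2=c\,d\bar z_2\otimes dz_2,\quad\bar\partial\theta_3=c\,(d\bar z_1\otimes dz_2+d\bar z_2\otimes dz_1).$$
Hence the symmetric differential
$$dz_2^2\,\theta_1+dz_1^2\,\theta_2-dz_1\,dz_2\,\theta_3$$
is holomorphic. With the four cubic monomials in $dz_1,dz_2$, it gives $\dim\cA_3(X,\Delta)\geq5$.

Now let $f_1dz_1+f_2dz_2+\sum\lambda_j\theta_j$ be an adapted $1$-form on a cover, and pull it back to a projective resolution of this cover. The $\theta_j$ induce a holomorphic frame of the relative logarithmic cotangent bundle over $A$. So the $\lambda_j$ are holomorphic, hence constant. The functions $f_1$ and $f_2$ are smooth, and
$$\bar\partial f_1=-c\,(\lambda_1d\bar z_1+\lambda_3d\bar z_2),\qquad\bar\partial f_2=-c\,(\lambda_3d\bar z_1+\lambda_2d\bar z_2).$$
On a compact K\"ahler manifold, a $\bar\partial$-exact antiholomorphic form vanishes. So the $\lambda_j$ are zero and $f_1$, $f_2$ are constant. Thus $q^+(X,\Delta)=2$.
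\end{proof}

\end{document}
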